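\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\IMG}{IMG}

\begin{document}
\title{Entropy of Ranges and Amenability in Dimension Two:\\ Penrose Tilings and Rational Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
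Chen, Xie and Zhao showed that the trace of a recurrent random walk has zero average entropy, by coding it at a cost controlled by the range. We combine entropy bounds, one of them analogous to theirs, with a form of recurrence for orthogonal representations, and prove the amenability of two families of groups of critical dimension two. The first consists of the topological full groups of linearly repetitive planar tilings. In particular, the Penrose tiling group is amenable. The second consists of the iterated monodromy groups of post-critically finite rational functions whose Julia set is the whole sphere. Together with a theorem of Matte Bon, Nekrashevych and Zheng, this shows that every post-critically finite rational function has an amenable iterated monodromy group.
\end{abstract}

\noindent\texttt{Keywords}: random walk, entropy, range, amenability, topological full group, iterated monodromy group

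\noindent\texttt{AMS subject classifications}: 43A07, 60B15, 20F69, 37F10, 37B52

\section{Introduction}

Let $G$ be a finitely generated group. The study of its amenability through random walks goes back to Kesten \cite{Kes}, and the role of entropy was developed by Kaimanovich and Vershik \cite{KV}. Entropy estimates gave the amenability of the Basilica group and of all groups generated by bounded automata \cite{BV,Kai,BKN,AAMV}. The latter class contains the iterated monodromy groups of post-critically finite polynomials. Matte Bon, Nekrashevych and Zheng \cite{MNZ} extended the method to contracting self-similar groups of conformal dimension less than $2$. This covers every post-critically finite rational function whose Julia set is not the whole sphere. A parallel line of work concerns topological full groups. They are amenable for minimal actions of $\Z$ \cite{JM}, but may contain free subgroups for minimal actions of $\Z^2$ \cite{EM}. Amenability is known for actions with recurrent orbits and suitably sparse singularities \cite{JNS}, and for interval exchanges of rank two \cite{JMMS}. Matte Bon \cite{MB} obtained zero entropy for subshifts of sufficiently slow, subquadratic complexity. Both lines leave a problem at dimension two. Is the iterated monodromy group amenable when the Julia set is the whole sphere? Is the Penrose tiling group of Chornyi, Juschenko and Nekrashevych \cite{CJN} amenable? To our knowledge both questions have remained open.

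We answer both in the affirmative. One of our entropy bounds has a parallel in the work of Chen, Xie and Zhao \cite{CXZ}, which follows that of Benjamini et al.\ \cite{BKYY}. They code the trace of a walk at a cost controlled by its range, so that recurrence makes the entropy sublinear. Here a group element moves many particles at once, and we code it by what these particles explore. In dimension two the length of such a code is linear in time, up to logarithms, and so proves nothing by itself. But the length is controlled by the squared norm of a cocycle, and the underlying representation turns out to be recurrent in a suitable sense. Recurrence lets us tilt the walk, at an arbitrarily small exponential cost, so that the code becomes arbitrarily short. Kesten's criterion then applies.

\section{Settings and Main Results}

Let $\Gamma$ be a group with identity $e$, and let $\mu$ be a symmetric probability measure on $\Gamma$ with finite support $S$. We write $H$ for Shannon entropy and $h(\mu)=\lim_n H(\mu^{*n})/n$ for the average entropy. Kesten's criterion \cite{Kes} says that $\langle S\rangle$ is amenable if and only if $\lim_n\mu^{*2n}(e)^{1/2n}=1$.

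Let $\pi$ be an orthogonal representation of $\Gamma$ on a separable real Hilbert space $\cH$. Let $b:\Gamma\to\cH$ be a cocycle, that is, $b(gg')=b(g)+\pi(g)b(g')$. For $0<\eps\le 1/6$, call a self-adjoint operator $\Sigma\ge I$ an \emph{$\eps$-cutoff} for $b$ if $\Sigma-I$ has finite rank and
\begin{equation}\label{eq:cutoff}
\|\Sigma^{-1/2}\pi(s)\Sigma^{1/2}-\pi(s)\|_{\HS}\le\eps,\qquad \|\Sigma^{-1/2}b(s)\|\le\eps\qquad(s\in S).
\end{equation}
Here $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. If $\pi$ permutes the vertices of a graph and $\Sigma$ is diagonal, then \eqref{eq:cutoff} asks that $\log\Sigma$ be finitely supported, be large where $b(s)$ lives, and have small Dirichlet energy. So the existence of cutoffs is a form of recurrence. It is a variant of Voiculescu's approximate units that are quasicentral in Hilbert--Schmidt norm \cite{Voi}. Our first result converts a cutoff into a tilted walk.

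\begin{thm}\label{thm:tilt}
Let $\Sigma$ be an $\eps$-cutoff for $b$, and let $T$ be an even integer with $T\ge\eps^{-4}(\tr(\Sigma-I)+2)$. Then there is a symmetric probability measure $\nu$ on $\Gamma$ such that
\begin{equation}\label{eq:tilt}
\nu\le e^{21\eps^2T}\mu^{*T}\qquad\text{and}\qquad \sum_g\nu(g)\|b(g)\|^2\le168\,\eps^2T .
\end{equation}
If $\bar\mu,\bar\nu$ are the images of $\mu,\nu$ in any quotient of $\Gamma$, then for all $n\ge1$,
\begin{equation}\label{eq:return}
\bar\mu^{*2nT}(e)\ge\exp\big(-42\eps^2nT-H(\bar\nu^{*n})\big).
\end{equation}
\end{thm}

Next we turn to tilings. Let $\Lambda\subset\R^2$ be a uniformly discrete and relatively dense set whose points carry colours from a finite set. The \emph{$R$-patch} at $x\in\Lambda$ is the coloured set $(\Lambda-x)\cap\{|y|\le R\}$. A function on $\Lambda$ is \emph{local} if, for some $R$, its value at $x$ depends only on the $R$-patch at $x$. We assume that there are constants $C_0$ and $a\ge0$ such that for every $R\ge2$:
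\begin{itemize}
\item[(P1)] there are at most $C_0R^2$ different $R$-patches;
\item[(P2)] each $R$-patch that occurs does so at a set of points of lower density at least $C_0^{-1}R^{-2}(\ln R)^{-a}$.
\end{itemize}
Densities are taken relative to $\Lambda$, along discs centred at the origin. The \emph{full group} $[[\Lambda]]$ consists of the bijections $x\mapsto xg$ of $\Lambda$ whose displacement $x\mapsto xg-x$ is local.

The set $\Lambda$ is \emph{linearly repetitive} if for some $C$ and all $R\ge1$, every $R$-patch occurs in every disc of radius $CR$. Then each $R$-patch has lower density at least $cR^{-2}$, so (P1) and (P2) hold with $a=0$. A tiling with finitely many tiles up to translation defines a coloured set, by marking a point in each tile. Penrose tilings are linearly repetitive, as are all primitive self-similar tilings of finite local complexity \cite{Sol,LP}. For a Penrose tiling, $[[\Lambda]]$ is the Penrose tiling group of \cite{CJN}.

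\begin{thm}\label{thm:tiling}
Under {\rm(P1)} and {\rm(P2)}, the group $[[\Lambda]]$ is amenable. In particular, the Penrose tiling group is amenable. More precisely, for each finitely supported symmetric probability measure $\mu$ on $[[\Lambda]]$ there is $C$ such that, for all large even $t$,
\[
\mu^{*t}(e)\ge\exp\Big(-C\,\frac{t\,(\ln\ln t)^2}{\ln t}\Big).
\]
\end{thm}

Finally, let $f:\Chat\to\Chat$ be a rational function of degree $d\ge2$. Let $P_f$ be the union of the forward orbits of its critical values. The function is \emph{post-critically finite} if $P_f$ is finite. In that case fix $z_0\notin P_f$. The group $\pi_1(\Chat\setminus P_f,z_0)$ acts by monodromy on $\bigsqcup_kf^{-k}(z_0)$, and its quotient by the kernel of this action is the \emph{iterated monodromy group} $\IMG(f)$; see \cite{Nek}.

\begin{thm}\label{thm:img}
The group $\IMG(f)$ is amenable for every post-critically finite rational function $f$ of degree at least $2$.
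\end{thm}

When the Julia set is not $\Chat$, this is the theorem of \cite{MNZ} quoted above. We prove the remaining case.

Sections \ref{sec:tilt}--\ref{sec:img} contain the proofs of Theorems \ref{thm:tilt}--\ref{thm:img}, in that order. The last two proofs are independent of each other. Each consists of an entropy bound and the construction of a cutoff. Section \ref{sec:related} gives consequences and states what remains open.

\section{Proof of Theorem \ref{thm:tilt}}\label{sec:tilt}

We shall use the standard inequality, for probability densities $p$ and $q$,
\begin{equation}\label{eq:hellinger}
\int(\sqrt p-\sqrt q)^2\le\int p\ln\frac pq .
\end{equation}
Let $\gamma$ be the standard Gaussian measure associated with $\cH$. Orthogonal maps preserve $\gamma$, and translations by vectors of $\cH$ are non-singular by the Cameron--Martin theorem. So the affine action $x\mapsto\pi(g)x+b(g)$ induces a unitary representation $U$ of $\Gamma$ on $L^2(\gamma)$. This is the Koopman representation of the non-singular Gaussian action studied in \cite{AIM}. The operator $U_g$ preserves positivity. It sends the square root of the density of a measure to that of the image measure. In particular,
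\begin{equation}\label{eq:coefficient}
\langle U_g1,1\rangle=e^{-\|b(g)\|^2/8}.
\end{equation}
Using recurrence to produce almost invariant vectors in such a space is modelled on the product constructions of \cite{JM,JNS}.

\begin{lem}\label{lem:gauss}
Let $\Sigma$ be an $\eps$-cutoff for $b$. Let $\xi^2$, with $\xi\ge0$, be the density with respect to $\gamma$ of the centred Gaussian measure $\gamma_\Sigma$ with covariance $\Sigma$. Then $\|U_s\xi-\xi\|^2\le5\eps^2$ for $s\in S$.
\end{lem}

\begin{proof}
The function $(U_s\xi)^2$ is the density of the Gaussian measure with mean $b(s)$ and covariance $\Sigma'=\pi(s)\Sigma\pi(s)^{-1}$. Both measures differ from $\gamma$ only on a finite-dimensional subspace. By \eqref{eq:hellinger} and the formula for the relative entropy of Gaussian measures,
\[
\|U_s\xi-\xi\|^2\le\tfrac12\|\Sigma^{-1/2}b(s)\|^2+\tfrac12\sum_i(t_i-1-\ln t_i),
\]
where the $t_i$ are the eigenvalues of $\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}$. This operator equals $(\pi(s)+B)(\pi(s)+B)^*$, where $\|B\|_{\HS}\le\eps$ by \eqref{eq:cutoff}. Hence $\sum_i(t_i-1)^2\le(2\eps+\eps^2)^2\le9\eps^2$, and in particular $t_i\ge1/2$. Since $t-1-\ln t\le(t-1)^2$ for $t\ge1/2$, the lemma follows.
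\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:tilt}.}
Put $D=\tr(\Sigma-I)$ and $q(x)=\langle(I-\Sigma^{-1})x,x\rangle\ge0$. Then
\[
\xi^2=(\det\Sigma)^{-1/2}e^{q/2}\le e^{q/2},\qquad\int q\,d\gamma_\Sigma=D .
\]
Let $\eta=\xi\,1_{\{q\le D/\eps^2\}}$. By Markov's inequality, $\|\xi-\eta\|\le\eps$ and $\|\eta\|^2\ge1-\eps^2$. Also $0\le\eta\le e^{D/(4\eps^2)}$. Lemma \ref{lem:gauss} gives $\|U_s\eta-\eta\|\le5\eps$ for $s\in S$. So the self-adjoint operator $\mathsf U=\sum_s\mu(s)U_s$ satisfies
\[
\frac{\langle\mathsf U\eta,\eta\rangle}{\|\eta\|^2}\ge1-\frac{25\eps^2}{2(1-\eps^2)}\ge1-13\eps^2\ge e^{-20\eps^2}.
\]
As $T$ is even, the spectral theorem and Jensen's inequality give $\langle\mathsf U^T\eta,\eta\rangle\ge\frac12e^{-20\eps^2T}$. By \eqref{eq:coefficient}, positivity and the choice of $T$,
\[
Z:=\sum_g\mu^{*T}(g)e^{-\|b(g)\|^2/8}=\langle\mathsf U^T1,1\rangle\ge e^{-D/(2\eps^2)}\langle\mathsf U^T\eta,\eta\rangle\ge e^{-21\eps^2T}.
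\]
Define
\[
\nu(g)=Z^{-1}\mu^{*T}(g)\,e^{-\|b(g)\|^2/8}.
\]
It is symmetric because $\|b(g^{-1})\|=\|b(g)\|$. The first part of \eqref{eq:tilt} is clear. The second follows from
\[
0\le\sum_g\nu(g)\ln\frac{\nu(g)}{\mu^{*T}(g)}=-\ln Z-\frac18\sum_g\nu(g)\|b(g)\|^2 .
\]
Finally, by \eqref{eq:tilt}, symmetry and Jensen's inequality,
\[
e^{42\eps^2nT}\bar\mu^{*2nT}(e)\ge\bar\nu^{*2n}(e)=\sum_g\bar\nu^{*n}(g)^2\ge e^{-H(\bar\nu^{*n})}.
\]
This is \eqref{eq:return}. \qed

\section{Proof of Theorem \ref{thm:tiling}}\label{sec:tiling}

Fix $\mu$ with support $S$, and let $\Gamma=\langle S\rangle$. After rescaling $\Lambda$ and changing $C_0$, we may assume that for $s\in S$ the displacement $xs-x$ has length at most $1$ and is determined by the $1$-patch at $x$. Then a product of $T$ generators moves $x$ by at most $T$, by a vector determined by the $T$-patch at $x$. In this section $C$ denotes constants depending only on $\Lambda$ and $S$.

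Choose a sequence of discs, centred at the origin and with radii tending to infinity, along which the average of every local function converges. Denote the limit by $m$. Elements of $\Gamma$ have bounded displacement, so $m$ is $\Gamma$-invariant. By (P2), the form $\langle\phi,\psi\rangle=m(\phi\cdot\psi)$ is an inner product on local functions $\Lambda\to\R^2$. Let $\cH$ be the completion, and put
\[
(\pi(g)\phi)(x)=\phi(xg),\qquad\tau(g)(x)=xg-x .
\]
Then $\pi$ is an orthogonal representation and $\tau$ is a cocycle.

Let $\nu$ be a symmetric probability measure with $\supp\nu\subset\supp\mu^{*T}$, where $T\ge2$. Let $Y_1,Y_2,\dots$ be independent with law $\nu$. For $n\ge1$ and $x\in\Lambda$ set
\[
x_j=xY_1\cdots Y_j,\qquad r(x)=\max_{0\le j\le n}|x_j-x|,\qquad\sigma^2=\sum_g\nu(g)\|\tau(g)\|^2 .
\]
We first bound the radius $r(x)$ of the range of a typical particle. The argument is the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}, in the discrete form of \cite{NPSS}.

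\begin{lem}\label{lem:radius}
We have $\E\,m(r^2)\le Cn\sigma^2$.
\end{lem}

\begin{proof}
Let $\Delta(x)=\sum_g\nu(g)(xg-x)$, so that $m(|\Delta|^2)\le\sigma^2$. For fixed $x$, the sums
\[
M_k=\sum_{j=1}^k\big(x_j-x_{j-1}-\Delta(x_{j-1})\big)
\]
form a martingale. Doob's inequality and the invariance of $m$ give $\E\,m(\max_{k\le n}|M_k|^2)\le4n\sigma^2$. Define $M_k^*$ in the same way from the reversed path $x_n,\dots,x_0$. The substitution
\[
(x,Y_1,\dots,Y_n)\mapsto(x_n,Y_n^{-1},\dots,Y_1^{-1})
\]
preserves $\E\,m$, so $M^*$ satisfies the same bound. Now
\[
2(x_k-x)=M_k-(M_n^*-M_{n-k}^*)+\Delta(x)-\Delta(x_k),
\]
and $\E\,m(\max_{k\le n}|\Delta(x_k)|^2)\le(n+1)\sigma^2$. The lemma follows.
\end{proof}

The next lemma plays the role of the coding of the trace in \cite{CXZ}. It refines the counting of Matte Bon \cite{MB}, in that each particle pays only for the patch which it actually explores.

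\begin{lem}\label{lem:code}
We have $H(\nu^{*n})\le C\,(\ln nT)^{a+1}\,(T^2+n\sigma^2)$.
\end{lem}

\begin{proof}
Fix $Y_1,\dots,Y_n$. Put $R(x)=\lceil r(x)\rceil+T$, so that $2\le R(x)\le(n+1)T$. Let $[x]$ be the set of points having the same $R(x)$-patch as $x$. For $j\le n$, the $R(x)$-patch at $x$ contains the $T$-patch at $x_j$. So induction on $j$ shows that $x'_j-x'=x_j-x$ for all $x'\in[x]$ and $j\le n$. In particular $R(x')=R(x)$ and $[x']=[x]$.

Thus the sets $[x]$ partition $\Lambda$, and the displacement of $Y_1\cdots Y_n$ is constant on each of them. Let $N$ be the number of classes. By (P2), each class satisfies $1\le C_0\,m(1_{[x]})R(x)^2(\ln R(x))^a$. Summing over the classes,
\[
N\le C_0\,m\big(R^2(\ln R)^a\big)\le C(\ln nT)^a\big(T^2+m(r^2)\big).
\]
For each class, record the radius $R(x)$, the $R(x)$-patch, and the point $x_n-x$ of that patch. End the list with a stop symbol. This list determines $Y_1\cdots Y_n$. By (P1) and uniform discreteness, its entries belong to a fixed alphabet of at most $(nT)^C$ symbols. Entropy is at most the expected length of a prefix code, measured in nats. Hence $H(\nu^{*n})\le C\ln(nT)\,\E(N+1)$, and Lemma \ref{lem:radius} completes the proof.
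\end{proof}

The cutoff comes from the logarithmic test function that proves recurrence under quadratic growth. We apply it to spaces of functions in place of balls of a graph.

\begin{lem}\label{lem:log}
Let $J\ge3$ be an integer and $1\le K\le J$. There is a self-adjoint $\Sigma\ge I$, with $\Sigma-I$ of finite rank and trace at most $CKJ^2$, such that for $s\in S$,
\[
\|\Sigma^{-1/2}\pi(s)\Sigma^{1/2}-\pi(s)\|_{\HS}\le\frac{C\ln K}{\sqrt{\ln J}},\qquad\|\Sigma^{-1/2}\tau(s)\|\le K^{-1/2}.
\]
\end{lem}

\begin{proof}
For $j\ge1$, let $V_j\subset\cH$ consist of the functions determined by the $j$-patch. Put $V_0=0$ and $W_j=V_j\ominus V_{j-1}$. By (P1), $\dim V_j\le Cj^2$. Since $\pi(s)^{\pm1}V_j\subset V_{j+1}$, the block $\pi_{ij}:W_j\to W_i$ of $\pi(s)$ vanishes for $|i-j|>1$. The blocks $\pi_{j+1,j}$ and $\pi_{j,j+1}$ are contractions of rank at most $\dim W_j$.

Let $\Sigma$ act on $W_j$ as multiplication by $e^{\varphi(j)}$, where
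\[
\varphi(j)=\ln K\cdot\max\Big(0,\,1-\frac{\ln j}{\ln J}\Big).
\]
The trace bound is clear. The bound for $\tau(s)$ holds because $\tau(s)\in W_1$ and $\|\tau(s)\|\le1$. The blocks of $\Sigma^{-1/2}\pi(s)\Sigma^{1/2}-\pi(s)$ are $(e^{(\varphi(j)-\varphi(i))/2}-1)\pi_{ij}$, and
\[
|\varphi(j+1)-\varphi(j)|\le\frac{\ln K}{j\ln J}\le1 .
\]
So the squared Hilbert--Schmidt norm is at most
\[
2\Big(\frac{\ln K}{\ln J}\Big)^2\sum_{j<J}\frac{\dim W_j}{j^2}.
\]
Each dyadic range of $j$ contributes at most $C$ to the sum, which is therefore at most $C\ln J$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:tiling}.}
For a large integer $J$, put
\[
\eps=\frac{C_1\ln\ln J}{\sqrt{\ln J}},\qquad\beta=(\ln J)^{a+1},\qquad K=\frac{\beta}{\eps^2},\qquad T=2J^3,\qquad n=T^2,
\]
where $C_1\ge1$ is a constant. For large $J$ we have $\eps\le1/6$ and $1\le K\le(\ln J)^{a+2}$. If $C_1$ is large enough, the operator $\Sigma$ of Lemma \ref{lem:log} is an $\eps$-cutoff for $b=\sqrt\beta\,\tau$. For large $J$ we also have $T\ge\eps^{-4}(\tr(\Sigma-I)+2)$.

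Let $\nu$ be given by Theorem \ref{thm:tilt}. Then $\sigma^2\le168\eps^2T/\beta$, and Lemma \ref{lem:code} yields
\[
\frac{H(\nu^{*n})}{nT}\le C(\ln J)^{a+1}\Big(\frac1T+\frac{\eps^2}{\beta}\Big)\le C\eps^2 .
\]
By \eqref{eq:return}, the asserted bound on $\mu^{*t}(e)$ holds at the times $t=2nT=16J^9$. It extends to all large even $t$, since $\mu^{*t}(e)$ is non-increasing along even times. By Kesten's criterion, every finitely generated subgroup of $[[\Lambda]]$ is amenable. Hence so is $[[\Lambda]]$. \qed

\section{Proof of Theorem \ref{thm:img}}\label{sec:img}

By \cite{MNZ} we may assume that the Julia set of $f$ is $\Chat$. Then no critical point is periodic, and the canonical orbifold of $f$ is a sphere with cone points of finite order at $P_f$. We use the following standard facts; see \cite[\S19]{Mil}, \cite[Appendix A]{McM} and \cite[Chapter 6]{Nek}.

The orbifold is Euclidean or hyperbolic, and $\IMG(f)$ is a quotient of its fundamental group. In the Euclidean case that group is virtually abelian, and we are done. In the hyperbolic case the orbifold has a universal covering $p:\D\to\Chat$, whose deck group $\Gamma$ is a cocompact Fuchsian group. We give $\D$ the metric of curvature $-1$. For $k\ge0$ let
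\[
\cL_k=\{F:\D\to\D\text{ holomorphic}:\ f^k\circ p\circ F=p\}.
\]
The group $\Gamma$ acts on $\cL_k$ on both sides by composition, and the following hold.
\begin{itemize}
\item[(O1)] If $p(\zeta)\notin P_f$, then $F\mapsto F\zeta$ is a bijection from $\cL_k$ onto $(f^k\circ p)^{-1}(p(\zeta))$.
\item[(O2)] There is $\theta<1$ such that every $F\in\cL_k$ is $\theta^k$-Lipschitz.
\item[(O3)] Fix $o\in p^{-1}(z_0)$. The map $F\mapsto p(Fo)$ identifies $\Gamma\backslash\cL_k$ with $f^{-k}(z_0)$, and the right action of $\Gamma$ with the monodromy action. So $\IMG(f)$ is the quotient of $\Gamma$ by the kernel of its right action on $\bigsqcup_k\Gamma\backslash\cL_k$.
\end{itemize}
By (O1), the left action on $\cL_k$ is free and has $d^k$ orbits. Let $\cF$ be a compact fundamental polygon of $\Gamma$. Choose a set $\cR_k$ of orbit representatives with $Eo\in\cF$ for $E\in\cR_k$. By (O1) again, composition is a bijection
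\begin{equation}\label{eq:factor}
\cL_l\times\cR_k\longrightarrow\cL_{l+k},
\end{equation}
and the same is true for any other set of representatives.

Fix a symmetric probability measure $\mu$ whose finite support $S$ generates $\Gamma$. Bars denote images in $\IMG(f)$. In this section $C$ denotes constants depending only on $f$, $o$, $\cF$, $S$ and the function $\chi$ fixed below. They never depend on the levels $k,l,N$.

We begin with the entropy bound. Coding an element by its lifts is the method of \cite{BV,Kai,MNZ}. The comparison of speed with entropy in the proof is due to Varopoulos \cite{Var}; compare \cite{EK}.

\begin{lem}\label{lem:lifts}
For every finitely supported symmetric probability measure $\nu$ on $\Gamma$ and every $N\ge0$,
\[
h(\bar\nu)\le8\sigma^2,\qquad\text{where}\quad\sigma^2=\sum_g\nu(g)\sum_{E\in\cR_N}\dist(Eo,Ego)^2 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:factor}, the family $(Eg)_{E\in\cR_N}$ determines the right action of $g$ on $\cL_k$ for all $k\ge N$. The monodromy actions on lower levels are quotients of the action on level $N$. So by (O3) this family determines $\bar g$.

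Let $Y_1,Y_2,\dots$ be independent with law $\nu$. For $E\in\cR_N$, the process $EY_1\cdots Y_j$ is a Markov chain on $\cL_N$ with the symmetric kernel $Q(y,z)=\nu\{g:yg=z\}$. Let $u_j^E$ be its law at time $j$. Put $\ell^E(y)=\dist(Eo,yo)$ and
\[
H_j=\sum_{E\in\cR_N}H(u_j^E),\qquad L_j=\sum_{E\in\cR_N}\sum_yu_j^E(y)\ell^E(y).
\]
Then $H(\bar\nu^{*j})\le H_j$. An orbit of $\Gamma$ has $O(e^r)$ points in a disc of radius $r$, so $\sum_ye^{-2\ell^E(y)}<\infty$. Gibbs' inequality therefore gives
\begin{equation}\label{eq:gibbs}
H_j\le c_N+2L_j,
\end{equation}
where $c_N$ does not depend on $j$.

Both $Q(y,z)u_j^E(y)$ and $Q(y,z)u_{j+1}^E(z)$ are probability measures on pairs $(y,z)$. The relative entropy of the first with respect to the second is $H(u_{j+1}^E)-H(u_j^E)$. By \eqref{eq:hellinger},
\[
\sum_{E,y,z}Q(y,z)\Big(\sqrt{u_j^E(y)}-\sqrt{u_{j+1}^E(z)}\Big)^2\le H_{j+1}-H_j .
\]
Each element of $\Gamma$ permutes the left orbits in $\cL_N$. Hence for every $j$,
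\[
\sum_{E,y,z}Q(y,z)u_j^E(y)\dist(yo,zo)^2=\sigma^2 .
\]
Using the symmetry of $Q$, and then the Cauchy--Schwarz inequality with the last two displays, we obtain
\begin{align*}
L_{j+2}-L_j&=\sum_{E,y,z}Q(y,z)\big(u_j^E(y)-u_{j+1}^E(z)\big)\big(\ell^E(z)-\ell^E(y)\big)\\
&\le2\sigma\sqrt{H_{j+1}-H_j}.
\end{align*}
The sequence $H_j$ is non-decreasing, so summing over even $j<2n$ gives $L_{2n}\le2\sigma\sqrt{nH_{2n}}$. Together with \eqref{eq:gibbs}, this implies $\limsup_nH_{2n}/(2n)\le8\sigma^2$.
\end{proof}

Now we define the cocycles. Fix a smooth compactly supported $\chi:\D\to\R^2$ with $\chi(\zeta)=\zeta$ on the $1$-neighbourhood of $\cF$. On $\cH_k=\ell^2(\cL_k;\R^2)$ put $(\pi_k(g)v)(F)=v(Fg)$. Define
\[
\Phi_k(\zeta)=\big(\chi(F\zeta)\big)_{F\in\cL_k}\in\cH_k,\qquad b_k(g)=\Phi_k(go)-\Phi_k(o).
\]
Near any $\zeta$ only finitely many coordinates of $\Phi_k$ are non-zero, so $\Phi_k$ is smooth. Since $\Phi_k(g\zeta)=\pi_k(g)\Phi_k(\zeta)$, the map $b_k$ is a cocycle. By (O2) and the choice of $\cR_N$ and $\chi$,
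\begin{equation}\label{eq:dominate}
\sum_{E\in\cR_N}\dist(Eo,Ego)^2\le C\|b_N(g)\|^2\qquad\text{if }\ \theta^N\dist(o,go)\le1 .
\end{equation}
The next lemma is where dimension two enters. Derivatives are measured in the hyperbolic metric, and $\nabla d$ denotes the covariant second derivative.

\begin{lem}\label{lem:area}
For all $k\ge0$ and $\zeta\in\D$,
\[
\sum_{E\in\cR_k}\|dE(\zeta)\|^2\le C,\qquad\|d\Phi_k(\zeta)\|+\|\nabla d\Phi_k(\zeta)\|\le C .
\]
\end{lem}

\begin{proof}
The function $J_k=\sum_{E\in\cR_k}\|dE\|^2$ is $\Gamma$-invariant. As $E$ is holomorphic, $\|dE\|^2$ is its Jacobian. By (O1), the maps $p\circ E|_{\cF}$, $E\in\cR_k$, together cover almost every point of $\Chat$ exactly once. The hyperbolic area descends to $\Chat$, so $\int_{\cF}J_k=\operatorname{area}(\cF)$. It follows that $\int_{B(\zeta,1)}J_k\le C$ for every $\zeta$.

Next, for any holomorphic $F:\D\to\D$,
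\[
\|dF(\zeta)\|^2+\|\nabla dF(\zeta)\|^2\le C\int_{B(\zeta,1)}\|dF\|^2 .
\]
Indeed, after composing with isometries we may assume $\zeta=F\zeta=0$. Then $F$ maps $B(0,1)$ into itself, where the hyperbolic and Euclidean metrics are comparable. So the inequality is Cauchy's estimate for $F'(0)$ and $F''(0)$.

Summing over $\cR_k$ gives
\[
\sum_{E\in\cR_k}\big(\|dE(\zeta)\|^2+\|\nabla dE(\zeta)\|^2\big)\le C .
\]
Each left orbit in $\cL_k$ contains at most $C$ maps $F$ with $F\zeta\in\supp\chi$, and $\|dF\|\le1$. The bounds for $\Phi_k$ now follow from the chain rule.
\end{proof}

\begin{lem}\label{lem:imgcutoff}
For each $\eps\in(0,1/6]$ there are $D$ and $N_0$ such that, for all $N\ge N_0$, the cocycle $b_N$ has an $\eps$-cutoff $\Sigma$ with $\tr(\Sigma-I)\le D$.
\end{lem}

\begin{proof}
Let $k\le N$ and $l=N-k$. By \eqref{eq:factor},
\[
\cH_N=\bigoplus_{E\in\cR_k}\cH_l,\qquad\Phi_N(\zeta)=\big(\Phi_l(E\zeta)\big)_{E\in\cR_k}.
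\]
Put
\[
\Theta_l(\zeta)=d\Phi_l(\zeta)\,d\Phi_l(\zeta)^*,\qquad A_k(\zeta)=\bigoplus_{E\in\cR_k}\Theta_l(E\zeta).
\]
The operator $\Theta_l(\zeta)$ is positive and has rank at most $2$. By Lemma \ref{lem:area}, it is bounded by $C$ and is $C$-Lipschitz in $\zeta$, in operator norm. Hence $\tr A_k(\zeta)\le Cd^k$.

The block of $A_k(\zeta)$ indexed by $E$ is $v_1\otimes v_1+v_2\otimes v_2$. Here $v_i$ is supported on $\cL_lE$, and $v_i(FE)$ is the derivative of $\chi\circ F$ along the $i$-th vector of an orthonormal frame at $E\zeta$. Since $\Gamma$ acts by isometries, this block does not change when $E$ is replaced by another representative of $\Gamma E$. Using the representatives $\cR_kg$, we get
\[
\pi_N(g)A_k(\zeta)\pi_N(g)^{-1}=A_k(g\zeta).
\]

Fix $s\in S$, write $A_k=A_k(o)$, and put $\delta_E=\dist(Eo,Eso)$ for $E\in\cR_k$. By (O2), and by integrating the first bound of Lemma \ref{lem:area} along the geodesic from $o$ to $so$,
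\begin{equation}\label{eq:delta}
\max_E\delta_E\le C\theta^k,\qquad\sum_E\delta_E^2\le C .
\end{equation}
The difference $B_k=\pi_N(s)A_k\pi_N(s)^{-1}-A_k$ has blocks $\Theta_l(Eso)-\Theta_l(Eo)$, of rank at most $4$ and norm at most $C\delta_E$. So its Hilbert--Schmidt norm is at most $C$, its operator norm at most $C\theta^k$, and its trace norm at most $Cd^k$. Therefore
\begin{equation}\label{eq:orth}
\|B_k\|_{\HS}\le C,\qquad|\langle B_k,B_{k'}\rangle_{\HS}|\le Cd^k\theta^{k'}\qquad(k,k'\le N).
\end{equation}

By Taylor's formula and Lemma \ref{lem:area}, the component of $b_N(s)$ indexed by $E$ is
\[
\Phi_l(Eso)-\Phi_l(Eo)=d\Phi_l(Eo)\,y_E+w_E,\qquad|y_E|=\delta_E,\quad\|w_E\|\le C\delta_E^2 .
\]
With \eqref{eq:delta} and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:control}
\langle b_N(s),v\rangle^2\le C\langle A_kv,v\rangle+C\theta^{2k}\|v\|^2\qquad(v\in\cH_N).
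\end{equation}

We now average over many scales. Given $K\ge1$ and integers $L,k_1\ge1$, choose $k_1<k_2<\dots<k_L$ with $d^{k_i}\theta^{k_{i+1}}\le1/L$. For $N\ge N_0:=k_L$ put
\[
\Sigma=I+\frac KL\sum_{i=1}^LA_{k_i}.
\]
Then $\tr(\Sigma-I)\le CKd^{k_L}=:D$, independently of $N$. Averaging \eqref{eq:control} over the $k_i$ gives $\langle b_N(s),v\rangle^2\le C(K^{-1}+\theta^{2k_1})\langle\Sigma v,v\rangle$. Taking $v=\Sigma^{-1}b_N(s)$, we get
\[
\|\Sigma^{-1/2}b_N(s)\|^2\le C(K^{-1}+\theta^{2k_1}).
\]
For $t,t'\ge1$ we have $|\sqrt{t'/t}-1|\le|t'-t|$. Comparing matrix entries in an eigenbasis of $\Sigma$, and then using \eqref{eq:orth},
\begin{align*}
\|\Sigma^{-1/2}\pi_N(s)\Sigma^{1/2}-\pi_N(s)\|_{\HS}&\le\|\pi_N(s)\Sigma-\Sigma\pi_N(s)\|_{\HS}\\
&=\frac KL\Big\|\sum_{i=1}^LB_{k_i}\Big\|_{\HS}\le\frac{CK}{\sqrt L}.
\end{align*}
Choosing first $K$ and $k_1$ large, and then $L$ large, we obtain \eqref{eq:cutoff}.
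\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:img}.}
Fix $\eps\in(0,1/6]$, and take $D$ and $N_0$ from Lemma \ref{lem:imgcutoff}. Fix an even $T\ge\eps^{-4}(D+2)$. Then choose $N\ge N_0$ so large that $\theta^N\dist(o,go)\le1$ for all $g\in\supp\mu^{*T}$. This order of choices is possible because $D$ does not depend on $N$.

Let $\nu$ be given by Theorem \ref{thm:tilt} for the cocycle $b_N$. By Lemma \ref{lem:lifts}, \eqref{eq:dominate} and \eqref{eq:tilt},
\[
h(\bar\nu)\le C\sum_g\nu(g)\|b_N(g)\|^2\le C\eps^2T .
\]
Letting $n\to\infty$ in \eqref{eq:return}, we find
\[
\lim_{n\to\infty}\frac{\ln\bar\mu^{*2n}(e)}{2n}\ge-21\eps^2-\frac{h(\bar\nu)}{2T}\ge-C\eps^2 .
\]
The constant does not depend on $\eps$, so the limit is $0$. By Kesten's criterion, $\IMG(f)$ is amenable. \qed

\section{Some Related Results}\label{sec:related}

\subsection{Subshifts and Simple Groups}

The topological full group of a $\Z^2$-subshift $X$ consists of the homeomorphisms of $X$ that act locally as shifts. The example of Elek and Monod \cite{EM} shows that freeness and minimality do not make it amenable. Linear repetitivity does.

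\begin{cor}
The topological full group of a free, minimal, linearly repetitive $\Z^2$-subshift is amenable.
\end{cor}

\begin{proof}
Let $\Lambda$ be $\Z^2$, coloured by a point $\omega$ of the subshift. By freeness, the orbit of $\omega$ is identified with $\Lambda$. Elements of the topological full group act on it with local displacement. The action is faithful because the orbit is dense. So the group embeds in $[[\Lambda]]$, and Theorem \ref{thm:tiling} applies.
\end{proof}

It is proved in \cite{CJN} that the derived subgroup of the Penrose tiling group is simple and finitely generated. Theorem \ref{thm:tiling} therefore gives the following.

\begin{cor}
The derived subgroup of the Penrose tiling group is a finitely generated infinite simple amenable group.
\end{cor}

\subsection{Limits of the Method}

\begin{rem}
Below dimension two, the theorems of \cite{MB,MNZ} give the stronger conclusion that the average entropy vanishes. We do not prove this at dimension two. Our bounds make the entropy small only for the tilted measure $\nu$. For $\mu$ itself, Lemmas \ref{lem:lifts} and \ref{lem:area} give only a constant upper bound on $h(\bar\mu)$. Whether these groups have the Liouville property is not settled here.
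\end{rem}

\begin{rem}
Dimension two is used in the bound $\sum_{j<J}j^{-2}\dim W_j\le C\ln J$ of Lemma \ref{lem:log}, and in the area identity of Lemma \ref{lem:area}. In higher dimension the corresponding quantities grow too fast. So our argument does not decide amenability for linearly repetitive tilings of $\R^3$, or for general contracting self-similar groups.
\end{rem}

\end{document}
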